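\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}

\begin{document}
\title{Optimal matching decompositions of random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\ge 3$ be fixed, let $k$ divide $n$ and let $C\log n/n^{k-1}\le p\le 1-n^{-1/3}$. We show that with high probability the binomial random $k$-uniform hypergraph $H$ can be decomposed into $\Delta(H)$ matchings, of which $\delta(H)$ are perfect. So the minimum degree determines exactly how many edge-disjoint perfect matchings $H$ contains, and the maximum degree determines its chromatic index. The lower bound on $p$ is within a constant factor of the threshold for a single perfect matching.
\end{abstract}
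\maketitle

\section{Introduction}

The only obstacle to packing Hamilton cycles into a random graph is its minimum degree. Frieze and Krivelevich~\cite{FK05} conjectured that for every $p$, whp $G_{n,p}$ has $\lfloor\delta(G_{n,p})/2\rfloor$ edge-disjoint Hamilton cycles. (As usual, \emph{whp} means with probability tending to $1$ as $n\to\infty$.) Knox, K\"uhn and Osthus~\cite{KKO1} obtained an approximate version for $pn\gg\log n$. The conjecture was later settled by the combined results of~\cite{KKO2,KS,KO}.

Much less is known for the random $k$-uniform hypergraph $H^k_{n,p}$, in which each $k$-subset of $[n]$ is an edge independently with probability $p$. Already the simplest Hamilton $\ell$-cycles, those with $\ell=0$, cause serious difficulties. These are the perfect matchings, and finding their threshold was Shamir's problem. Johansson, Kahn and Vu~\cite{JKV} showed that the threshold has order $\log n/n^{k-1}$. Kahn~\cite{KahnHit} proved that in the random hypergraph process, whp a perfect matching appears when the last isolated vertex disappears. The analogue of the conjecture of Frieze and Krivelevich is the following.

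\begin{conj}\label{conj}
Let $k\ge3$ and $k\mid n$. For every $p$, whp $H^k_{n,p}$ contains $\delta(H^k_{n,p})$ edge-disjoint perfect matchings.
\end{conj}

Frieze and Krivelevich~\cite{FK12} found perfect matchings covering almost all edges when $p\gg\log^2n/n$. Ferber and Vu came within a polylogarithmic factor of the threshold.

\begin{thm}[Ferber and Vu~\cite{FV}]\label{FV}
If $k\ge3$, $k\mid n$ and $p\ge\log^{5k}n/n^{k-1}$, then whp $H^k_{n,p}$ contains $(1-o(1))p\binom{n-1}{k-1}$ edge-disjoint perfect matchings.
\end{thm}

They expressed the belief that the same conclusion holds for all $p\gg\log n/n^{k-1}$. We confirm this, and we replace the approximate count by the exact one. We also decompose the remaining edges optimally.

\begin{thm}\label{main}
For every $k\ge3$ there is a constant $C$ such that the following holds. Suppose that $k\mid n$ and
$$\frac{C\log n}{n^{k-1}}\le p\le 1-n^{-1/3}.$$
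Then whp the edges of $H=H^k_{n,p}$ can be partitioned into $\Delta(H)$ matchings, of which $\delta(H)$ are perfect.
\end{thm}

Neither number can be improved, as one sees by looking at a vertex of maximum or minimum degree. The lower bound on $p$ has the right order for a packing result, since for small $C$ there are isolated vertices whp. Theorem~\ref{main} does not settle Conjecture~\ref{conj} completely. It leaves open the case when $pn^{k-1}/\log n$ is bounded by $C$, and the case $p>1-n^{-1/3}$. For $p=1$ the conjecture is Baranyai's theorem~\cite{Bar}.

Theorem~\ref{main} implies that whp $H$ is of Class~1, i.e.\ that its chromatic index equals $\Delta(H)$. Erd\H{o}s and Wilson~\cite{EW} proved this for almost all graphs. Very recently Chaterjee, Ferber, Sales and Shurman~\cite{CFSS} showed that almost all $3$-uniform hypergraphs are of Class~1. When $k\mid n$, we obtain this property for every uniformity, and already for logarithmic degrees.

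Ferber, Luh, Montealegre and Nguyen~\cite{FLMN} proved a version of Theorem~\ref{FV} for loose Hamilton cycles. An exact result for these remains an attractive problem. A loose cycle is not regular, so the natural upper bound in our range comes from the number of edges, and attaining it would leave only $O(n)$ edges unused.

\section{Notation and organization of the paper}

Throughout, $k\ge3$ is fixed and $n$ is large. We identify a $k$-graph $G$ with its set of edges. We write $d_G(v)$ for the degree of $v$, and $\Delta_2(G)$ for the largest number of edges containing two given vertices. The number of perfect matchings of $G$ is $\Phi(G)$. For a set $U$ of vertices, $G[U]$ is the subgraph induced by $U$ and $G-U$ is obtained by deleting $U$. A \emph{perfect matching on $U$} is a perfect matching of $G[U]$. A \emph{$\zeta$-thinning} of a set keeps each element independently with probability $\zeta$.

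Constants implicit in $O(\cdot)$ depend only on $k$, and those in $O_\gamma(\cdot)$ may also depend on $\gamma$. We write $a=b\pm c$ for $|a-b|\le c$. In a hierarchy of constants, $a\ll b$ means that $a$ is sufficiently small in terms of $b$. Logarithms are natural. For $p$ as in Theorem~\ref{main}, let
$$N=\binom{n-1}{k-1},\qquad d=pN,\qquad d_*=p(1-p)N,\qquad \tau=\sqrt{d_*\log n},\qquad \eps=\frac1{2000}.$$
So $d$ and $d_*$ are the mean and variance of a degree. By increasing $C$ we can make $\tau/\log n=d_*/\tau$ larger than any given constant.

We reveal $H$ in layers of geometrically decreasing density, an idea taken from~\cite{KKO2}. In each round we split the unused edges seen so far into almost perfect matchings by a theorem of Kahn~\cite{KahnList}. We then complete these matchings using the next layer. Such a completion step also appears in~\cite{FV}, where each matching receives its own random edges. This costs a logarithmic factor, which we cannot afford.

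We avoid the loss by using the same random edges many times. Section~\ref{sec:ldb} collects probabilistic estimates. In Section~\ref{sec:recycle} we show that after a random perfect matching is removed, a random $k$-graph still contains a \emph{binomial} random $k$-graph whose expected degree is smaller by only a constant. In Section~\ref{sec:complete} we deduce the completion lemma, and Section~\ref{sec:colour} contains two colouring results.

Theorem~\ref{main} is proved in Section~\ref{sec:proof}. The rounds just described would stall when the unused degrees have order $\tau$, because the degrees of $H$ fluctuate by this much. So well before that point we identify the few vertices whose degree may be close to $\delta(H)$, and decide how each later matching will cover them. We also set aside a random subgraph which takes up the excess degree of all other vertices. This allows us to reach $\delta(H)$ exactly.

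\section{Large deviation bounds}\label{sec:ldb}

Part (i) below is Bernstein's inequality. Part (ii) is the usual moderate deviation estimate (see~\cite{Feller}).

\begin{lemma}\label{chernoff}
Let $Y$ be a sum of independent indicator variables, with mean $\mu$ and variance $\sigma^2$.
\begin{itemize}
\item[(i)] $\pr(|Y-\mu|\ge x)\le2\exp(-x^2/(2\sigma^2+x))$. In particular, with probability at least $1-n^{-10k}$ we have $Y=\mu\pm O(\sigma\sqrt{\log n}+\log n)$ and $Y\le2\mu+O(\log n)$.
\item[(ii)] For each $\eps'>0$ there is $C'$ such that the following holds. If $Y$ is binomial, $\sigma^2\ge C'\log n$ and $1\le x\le2$, then each of the events $Y\le\mu-x\sigma\sqrt{\log n}$ and $Y\ge\mu+x\sigma\sqrt{\log n}$ has probability $n^{-x^2/2\pm\eps'}$.
\end{itemize}
\end{lemma}

A hypergeometric variable is distributed as a sum of independent indicators, so (i) also applies to sums of independent hypergeometric variables.

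Let $B^*$ be the set of vertices $v$ of $H$ with $|d_H(v)-d|\ge(\sqrt2-6\eps)\tau$.

\begin{lemma}\label{degrees}
Under the assumptions of Theorem~\ref{main}, whp the following hold.
\begin{itemize}
\item[(i)] Both $d-\delta(H)$ and $\Delta(H)-d$ lie between $(\sqrt2-\eps)\tau$ and $2\tau$.
\item[(ii)] $|B^*|\le n^{1/100}$.
\item[(iii)] If $d\le n^{1/10}$, then the union of two intersecting (possibly equal) edges contains at most one vertex of $B^*$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{chernoff}(ii), a given degree differs from $d$ by more than $2\tau$ with probability $o(1/n)$, and a given vertex lies in $B^*$ with probability at most $n^{-1+10\eps}$. This gives the upper bounds in (i), as well as (ii).

Fix a set $R$ of $\lfloor n^{1-\eps/2}\rfloor$ vertices. For $v\in R$, let $Y_v$ count the edges which meet $R$ exactly in $v$. These are independent binomial variables with variance $(1-o(1))d_*$. Each is at least $(\sqrt2-\eps/2)\tau$ below its mean with probability at least $n^{-1+0.6\eps}$, so whp this happens for some $v\in R$. The variables $d_H(v)-Y_v$ have variance $o(d_*)$, so whp all of them are within $\eps\tau/2$ of their means. Hence $\delta(H)\le d-(\sqrt2-\eps)\tau$. The argument for $\Delta(H)$ is the same.

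For (iii), the expected number of pairs of intersecting edges is $O(nd^2)$. Condition on the presence of one such pair, and take distinct $u,v$ in its union. With probability at least $1-n^{-10k}$, only $O(\log n)$ edges contain both $u$ and $v$. The numbers of further edges containing $u$ but not $v$, and $v$ but not $u$, are independent binomial variables with mean $d-o(1)$ and variance $(1-o(1))d_*$. So $u,v\in B^*$ with probability at most $n^{-2+25\eps}$. Finally, $nd^2\cdot n^{-2+25\eps}=o(1)$.
\end{proof}

Let $\kappa=1$ if $d\le n^{1/10}$, and let $\kappa=n^{1/100}$ otherwise. Parts (ii) and (iii) imply that for every $G\subseteq H$,
\begin{equation}\label{few}
\text{each vertex $v$ lies in at most $\kappa\Delta_2(G)$ edges of $G$ which meet $B^*\setminus\{v\}$.}
\end{equation}

The next lemma says that a sparse thinning of a random set is hardly affected by the choice of that set. It is a form of the strong data processing inequality for relative entropy.

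\begin{lemma}\label{thin}
Let $A$ be an $\alpha$-thinning of a finite set $X$, let $G$ be a $\zeta$-thinning of $A$ and let $f:2^X\to[0,1]$. Then for all $y>0$,
$$\pr\big(\ex[f(G)\mid A]\ge2\ex f(G)+\zeta y\big)\le e^{-y}.$$
\end{lemma}

\begin{proof}
Suppose that the event has probability $\beta>0$. Let $\pi,\pi'$ be the laws of $A,G$, and let $\nu,\nu'$ be their laws conditional on the event. Then $\mathrm{KL}(\nu\|\pi)=\log(1/\beta)$.

Order $X$. Under the conditional law, let $b_x$ be the probability that $x\in A$, given the restriction of $A$ to the earlier elements. Given the corresponding restriction of $G$ instead, the probability that $x\in G$ is a conditional expectation of $\zeta b_x$. Write $h(b\|a)$ for the relative entropy of two Bernoulli laws. It is jointly convex and $h(0\|0)=0$, so $h(\zeta b\|\zeta a)\le\zeta h(b\|a)$. The chain rule and Jensen's inequality now give
$$\mathrm{KL}(\nu'\|\pi')\le\sum_x\ex_\nu h(\zeta b_x\|\zeta\alpha)\le\zeta\sum_x\ex_\nu h(b_x\|\alpha)=\zeta\log(1/\beta).$$
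By the variational formula for relative entropy,
$$2\ex f+\zeta y\le\ex_{\nu'}f\le\mathrm{KL}(\nu'\|\pi')+\log\ex e^{f}\le\zeta\log(1/\beta)+(e-1)\ex f.$$
Hence $\beta\le e^{-y}$.
\end{proof}

\section{Removing a random perfect matching}\label{sec:recycle}

In this section $u$ is a large multiple of $k$, and
$$G=H^k_{u,\theta},\qquad \theta\le 1/2,\qquad D=\theta\binom{u-1}{k-1}.$$
We use the solution of Shamir's problem in the following form. The stated error probability follows from~\cite[Theorem~3]{Bell}, as the uniform distribution on the perfect matchings of the complete $k$-graph is $O(u^{1-k})$-spread.

\begin{thm}[\cite{JKV,FKNP,Bell}]\label{shamir}
There is $K_0=K_0(k)$ such that if $D\ge K_0\log u$, then $G$ has a perfect matching with probability at least $1-u^{-10k}$.
\end{thm}

We first show that no $k$-set is much more useful for perfect matchings than an average edge. The argument is essentially that of Johansson, Kahn and Vu~\cite{JKV}. We include it because we need the conclusion in this explicit form. The first step uses planting, as in~\cite{MNSZ}.

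\begin{lemma}\label{flat}
There are $C_1\ge2$ and $K$, depending only on $k$, such that if $D\ge K\log u$, then with probability at least $1-u^{-4k}$,
\begin{equation}\label{eqflat}
\Phi(G)>0\quad\text{and}\quad\Phi(G-Z)\le C_1\Phi(G)/D\ \text{ for every $k$-set $Z$.}
\end{equation}
\end{lemma}

\begin{proof}
We choose $K$ last, large enough that each application of Lemma~\ref{chernoff}(i) below fails with probability at most $u^{-10k}$. There are $O(u^{k+1})$ such applications. In particular, we may assume that $\Delta(G)\le2D$.

We can couple $G$ to contain two independent copies $G_1,G_2$ of $H^k_{u,\theta/2}$. Let $S$ be a uniformly random perfect matching of $G_1$, or of the complete $k$-graph if $G_1$ has none. By symmetry, $S$ is uniformly distributed. So $G_2\cup S$ equals a given $k$-graph $g$ with probability $\pr(G_2=g)\Phi(g)/\ex\Phi(G_2)$. It follows that $\Phi(G_2\cup S)\ge e^{-u}\ex\Phi(G_2)$ with probability at least $1-e^{-u}$. Moreover,
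$$\ex\Phi(G_2)=\frac{u!\,(\theta/2)^{u/k}}{(k!)^{u/k}(u/k)!}\ge\Big(\frac{D}{2e^k}\Big)^{u/k}.$$
By Theorem~\ref{shamir}, we may therefore assume that
\begin{equation}\label{count}
\log\Phi(G)\ge(u/k)\log D-O(u).
\end{equation}

Put $w(Z)=\Phi(G-Z)$. We claim that there is $c=c(k)>0$ with the following property.
\begin{equation}\label{switch}
\parbox{0.85\textwidth}{If $w(Z)\ge\Phi(G)/D^2$ and $v\in Z$, then $w((Z\setminus\{v\})\cup\{y\})\ge cw(Z)$ for at least $u/2$ vertices $y\notin Z$.}
\end{equation}
Choose a perfect matching of $G-Z$ uniformly at random. Let $e_y$ be its edge at $y$, and let $h_y$ be the entropy of $e_y$. Shearer's inequality gives $k\log w(Z)\le\sum_{y\notin Z}h_y$, and each $h_y$ is at most $\log(2D)$. So by~\eqref{count}, at least $u/2$ vertices $y$ satisfy $h_y\ge\log D-a_1$, for some $a_1=a_1(k)$. Fix such a $y$.

The values of $e_y$ with probability below $1/(8D)$ have total probability at most $1/4$. If those with probability above $a_2/D$ have total probability $\mu$, then
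$$h_y\le\log2+\mu\log(D/a_2)+(1-\mu)\log(2D)=\log(4D)-\mu\log(2a_2).$$
So $\mu\le1/4$ for a suitable $a_2=a_2(k)\ge1$. Thus at least $c_1D$ values of $e_y$ have probability at least $1/(8D)$, where $c_1=1/(2a_2)$.

For a $(k-1)$-set $T$ disjoint from $Z\cup\{y\}$, let $w'(T)=\Phi(G-(Z\cup\{y\}\cup T))$. We have shown that at least $c_1D$ sets $T$ with $T\cup\{y\}\in G$ satisfy $w'(T)\ge w(Z)/(8D)$. Let $\mathcal T$ consist of the $\lfloor\frac{c_1}3\binom{u-1}{k-1}\rfloor$ sets with the largest values of $w'$, with ties broken by a fixed rule. This family is independent of the edges at $y$ and at $v$. So by Lemma~\ref{chernoff}(i) we may assume, simultaneously for all $Z,v,y$, that fewer than $c_1D$ members of $\mathcal T$ form an edge with $y$, and that at least $c_1D/4$ form an edge with $v$.

The first property shows that some $T\notin\mathcal T$ has $w'(T)\ge w(Z)/(8D)$. Hence so does every $T\in\mathcal T$. The second property then gives
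$$w((Z\setminus\{v\})\cup\{y\})=\sum_{T:\,T\cup\{v\}\in G}w'(T)\ge\frac{c_1}{32}w(Z),$$
which proves~\eqref{switch}.

Let $w^*=\max_Zw(Z)$. We may assume that $w^*\ge\Phi(G)/D$. Start from a set attaining $w^*$, and replace its $k$ vertices one at a time using~\eqref{switch}. This is possible as $c^k\ge1/D$. We obtain at least $(u/2)^k/k!\ge2^{-k}\binom uk$ sets $Z$ with $w(Z)\ge c^kw^*$. Some vertex $y$ lies in at least $2^{-k}\binom{u-1}{k-1}$ of them.

The values $w(Z)$ with $Z\ni y$ are independent of the edges at $y$. So we may assume, simultaneously for all $y$, that among the $\lceil2^{-k}\binom{u-1}{k-1}\rceil$ sets $Z\ni y$ with the largest values there are at least $2^{-k-1}D$ edges of $G$. Then
$$\Phi(G)=\sum_{Z\in G:\,y\in Z}w(Z)\ge2^{-k-1}Dc^kw^*,$$
as required.
\end{proof}

The following lemma is the key to reusing random edges. The coupling is built one edge at a time, as for instance in~\cite{Riordan}.

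\begin{lemma}\label{recycle}
Suppose that $D\ge K\log u$ and let $\lambda=2C_1/\binom{u-1}{k-1}$. Let $S$ be a uniformly random perfect matching of $G$, with $S=\emptyset$ if there is none. Then $(G,S)$ can be coupled with a copy $G'$ of $H^k_{u,\theta-\lambda}$ so that, with probability at least $1-\theta u-u^{-2k}$, we have $S\ne\emptyset$ and $G'\subseteq G\setminus S$.
\end{lemma}

\begin{proof}
List the $k$-sets as $x_1,x_2,\dots$. Let $\mathcal G_i$ be the $\sigma$-algebra generated by $S$ and $G\cap\{x_1,\dots,x_{i-1}\}$. Put
$$q_i=\pr(x_i\in G\mid\mathcal G_i),\qquad\beta_i=\pr(\text{\eqref{eqflat} fails}\mid\mathcal G_i).$$
By Lemma~\ref{flat} and Markov's inequality, with probability at least $1-u^{-2k}$ we have $\beta_i\le u^{-k}$ for all $i$. This implies that $S\ne\emptyset$.

We claim that if $\beta_i\le u^{-k}$ and $x_i\notin S$, then $q_i\ge\theta-\lambda$. We may assume that $q_i<\theta$. If $s$ is a perfect matching of $g$, then $\pr(G=g,S=s)=\pr(G=g)/\Phi(g)$. Comparing each $g\not\ni x_i$ with $g\cup\{x_i\}$, we obtain
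$$\frac{q_i}{1-q_i}=\frac{\theta}{1-\theta}\,\ex\Big[\frac{\Phi(G)}{\Phi(G\cup\{x_i\})}\ \Big|\ \mathcal G_i,\ x_i\notin G\Big].$$
Under this conditioning, \eqref{eqflat} fails with probability at most $\beta_i/(1-q_i)\le2u^{-k}$. When \eqref{eqflat} holds, the ratio is at least $1-C_1/D$, because $\Phi(G\cup\{x_i\})=\Phi(G)+\Phi(G-x_i)$. So the expectation is at least $1-2C_1/D$. As $1-q_i\ge1-\theta$, we get $q_i\ge\theta(1-2C_1/D)=\theta-\lambda$, as claimed.

Now construct $G'$ using independent coin flips. If $x_i\notin S$ and $q_i\ge\theta-\lambda$, include $x_i$ with probability $(\theta-\lambda)/q_i$ when $x_i\in G$, and exclude it when $x_i\notin G$. In all other cases include $x_i$ with probability $\theta-\lambda$, whether or not it lies in $G$. Given $\mathcal G_i$ and the earlier coins, $x_i$ is included with probability exactly $\theta-\lambda$. So $G'$ has the required law. If all $\beta_i$ are at most $u^{-k}$, then $G'\subseteq G\setminus S$ unless an edge of $S$ is included. The latter has probability at most $\theta u$.
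\end{proof}

\section{Perfect matchings on prescribed vertex sets}\label{sec:complete}

A \emph{$(\gamma,s)$-system} is a list $U_1,\dots,U_m$ of subsets of $[n]$ such that each $|U_i|$ is a multiple of $k$ and is at least $\gamma n$, and every $k$-set lies in $U_i$ for at most $s$ values of $i$. A $k$-graph \emph{completes} the system if it contains edge-disjoint perfect matchings on $U_1,\dots,U_m$. Counting $k$-sets shows that $m=O_\gamma(s)$.

Let $K_1=K_1(k)$ be such that a sum of independent indicators with mean at most $\log n$ exceeds $K_1\log n$ with probability at most $n^{-10k}$.

\begin{lemma}\label{sparse}
There is $C_2=C_2(k)$ such that the following holds for every fixed $\gamma>0$. Let $\rho_0=C_2\log n/(\gamma n)^{k-1}$. Then $H^k_{n,\rho_0}$ completes any given $(\gamma,K_1\log n)$-system with probability at least $1-n^{-2/3}$.
\end{lemma}

\begin{proof}
Let $\theta=2K(k-1)!\log n/(\gamma n)^{k-1}$ and $P_0=H^k_{n,\theta}$. We construct $P_1,\dots,P_m$, each distributed as $P_0$. Given $P_{i-1}$, apply Lemma~\ref{recycle} to $P_{i-1}[U_i]$. This gives $S_i$, as well as a binomial $k$-graph $G_i'$ on $U_i$ with edge probability $\theta-\lambda_i$, where $\lambda_i=O((\gamma n)^{1-k})$. Let $Y_i$ be a new independent binomial $k$-graph on $U_i$ with edge probability $\lambda_i/(1-\theta+\lambda_i)$. Then $G'_i\cup Y_i$ has edge probability $\theta$, and it is independent of the edges of $P_{i-1}$ not contained in $U_i$. Obtain $P_i$ from $P_{i-1}$ by replacing $P_{i-1}[U_i]$ with $G_i'\cup Y_i$.

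With probability $1-O(m\theta n)$, for every $i$ the set $S_i\subseteq P_{i-1}$ is a perfect matching on $U_i$, and $P_i\subseteq(P_{i-1}\setminus S_i)\cup Y_i$. The $k$-graphs $P_0,Y_1,\dots,Y_m$ are independent. For any $k$-set, its probabilities of lying in them sum to at most $\theta+K_1\log n\cdot O((\gamma n)^{1-k})\le\rho_0$. So their union can be coupled inside $H^k_{n,\rho_0}$, and they are pairwise edge-disjoint with probability at least $1-n^k\rho_0^2$. In that case an edge of $S_i$ never returns to a later $P_j$, so the $S_i$ are edge-disjoint. Since $k\ge3$, the total failure probability is $O_\gamma(\log^2n/n)$.
\end{proof}

In our application, a new layer is a thinning of the set $A$ of those $k$-sets which have not appeared so far, and the sets $U_i$ depend on $A$. So we need a statement which holds for all systems at once.

\begin{lemma}\label{complete}
There is $C_0=C_0(k)$ such that the following holds for every fixed $\gamma>0$. Let $\alpha\ge n^{-1/3}$. With probability at least $1-2^{-n}$, the $k$-graph $A=H^k_{n,\alpha}$ has the following property. For every $(\gamma,s)$-system with $s\ge\log n$, and every $\rho$ with
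$$C_0s/(\gamma n)^{k-1}\le\rho\le\alpha,$$
a $(\rho/\alpha)$-thinning of $A$ completes the system with probability at least $1-1/n$.
\end{lemma}

\begin{proof}
Fix a $(\gamma,K_1\log n)$-system and let $f(G)$ be the indicator that $G$ does not complete it. Apply Lemma~\ref{thin} with $\zeta=\rho_0/\alpha$ and $y=n\log^2n$. We have $\ex f\le n^{-2/3}$ by Lemma~\ref{sparse}, and $\zeta y=O_\gamma(n^{-2/3}\log^3n)$. There are only $2^{O_\gamma(n\log n)}$ such systems. So with probability at least $1-2^{-n}$, the $k$-graph $A$ is such that for each of them, a $\zeta$-thinning of $A$ fails to complete it with probability at most $n^{-1/2}$. Fix such an $A$.

Given a $(\gamma,s)$-system, let $g=\lceil s/\log n\rceil$, and note that $g\le n^k$. A random assignment shows that the system can be split into $g$ lists, each of which is a $(\gamma,K_1\log n)$-system. Split a $(\rho/\alpha)$-thinning of $A$ randomly into $g$ parts, one for each list. Each part is a $\rho/(\alpha g)$-thinning of $A$, and $\rho/(\alpha g)\ge(2k+2)\zeta$ if $C_0$ is large. So each part can be coupled to contain $2k+2$ independent $\zeta$-thinnings of $A$. It therefore fails to complete its list with probability at most $n^{-k-1}$. A union bound finishes the proof.
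\end{proof}

\section{Edge-colourings}\label{sec:colour}

An edge-colouring is \emph{proper} if each colour class is a matching.

\begin{thm}[Kahn~\cite{KahnList}]\label{kahn}
For all $k$ and $\eta>0$ there are $\eta'>0$ and $D'$ such that the following holds for $D\ge D'$. Let $G$ be a $k$-graph with $\Delta(G)\le D$ and $\Delta_2(G)\le\eta'D$. If each edge is given a list of at least $(1+\eta)D$ colours, then $G$ has a proper edge-colouring from these lists.
\end{thm}

At the vertices of extreme degree we have no spare colours. For these we use the next lemma.

\begin{lemma}\label{stars}
Let $G$ be a $k$-graph with $\Delta(G)\le t$, all of whose edges meet a set $B$. Suppose that
\begin{itemize}
\item[(a)] the union of any two intersecting (possibly equal) edges contains only one vertex of $B$, or
\item[(b)] $4k|B|\Delta_2(G)\le t$.
\end{itemize}
Then $G$ has a proper edge-colouring with $t$ colours.
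\end{lemma}

\begin{proof}
In case (a), give distinct colours to the edges at each vertex of $B$.

In case (b), let $a=|B|\Delta_2(G)$. Each vertex $v$ lies in at most $a$ edges meeting $B\setminus\{v\}$. So we can colour the edges with at least two vertices in $B$ greedily. Next consider each $b\in B$ in turn. Let $t_b\ge t-a\ge t/2$ be the number of colours not yet used at $b$. There are at most $t_b$ uncoloured edges at $b$, and each of them meets $B$ only in $b$. Such an edge meets at most $ka\le t_b/2$ of the classes of these $t_b$ colours. Each of these classes covers at most $k|B|$ vertices, so it meets at most $ka\le t_b/2$ edges at $b$. By Hall's theorem we can give the uncoloured edges at $b$ distinct colours while keeping the colouring proper.
\end{proof}

\section{Converting colour classes into perfect matchings}\label{sec:proof}

We now prove Theorem~\ref{main}. Write $\delta=\delta(H)$ and $\Delta=\Delta(H)$. Choose constants
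$$1/C\ll\xi\ll\eta\ll\gamma\ll1/C_0,\ 1/k,\ \eps.$$

\subsection*{The layers}
Give each $k$-set an independent uniform label in $[0,1]$, and let $H$ consist of the $k$-sets with label at most $p$. Put $r=\eps\tau$, and for $j\ge0$ define $D_j$ and $p_j$ by
$$D_j=2^{-j-1}(d-r),\qquad(p-p_j)N=(1+2\eta)D_j+r.$$
Let $H_j$ consist of the $k$-sets with label at most $p_j$. Let $A_j$ consist of all other $k$-sets, and let $\alpha_j=1-p_j\ge n^{-1/3}$.

Let $J$ be the first index with $D_J\le\xi d_*$, and let $T$ be the first index with $D_T\le\gamma r$. Then $0<J<T=O(\log n)$, and
\begin{equation}\label{sizes}
D_J\ge\xi d_*/2,\qquad D_T\ge\gamma r/2,\qquad\tau\le\xi D_J.
\end{equation}
Put $c_j=\log n+(D_j+\tau)/\sqrt n$. We have
\begin{equation}\label{cj}
c_j\le2c_{j+1}\quad\text{and}\quad\kappa c_j\le\xi D_j\qquad(j\le T).
\end{equation}
Indeed, if $\kappa=1$ then the second inequality holds because $\tau/\log n$ is large. Otherwise it holds because $\tau\ge n^{1/20}$.

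Whp the conclusions of Lemma~\ref{degrees} hold, and so do the following for all $j\le T$.
\begin{itemize}
\item[(H1)] Every degree in $H\setminus H_j$ is $(1+2\eta)D_j+r\pm\eta D_j/100$. If $j\ge J$, the error is at most $\eta D_T/100$.
\item[(H2)] $\Delta_2(H_0)=O(c_0)$ and $\Delta_2(H\setminus H_j)=O(c_j)$.
\item[(H3)] $A_j$ has the property in Lemma~\ref{complete}, for both of the parameters $\gamma/2$ and $1/2$.
\item[(H4)] For every vertex $v$ and all $z\in[0,1]^n$,
$$\sum_{S:\,S\cup\{v\}\in A_J}z_S=\alpha_J\sum_Sz_S\pm\frac{\alpha_JN}{\log n}.$$
Here $S$ ranges over $(k-1)$-sets avoiding $v$, and $z_S=\prod_{y\in S}z_y$.
\end{itemize}
Properties (H1) and (H2) follow from Lemma~\ref{chernoff}(i). For $j\ge J$, note that the error in (H1) is $O(\sqrt\xi\,\tau)$. By multilinearity it suffices to check (H4) for $z\in\{0,1\}^n$. For each such $z$ and each $v$, the failure probability is at most $2\exp(-\alpha_JN/(3\log^2n))\le e^{-2n}$.

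\subsection*{The rounds}
There are rounds $0,1,\dots,T$. Define
$$M_j=\lfloor d-r-2D_j\rfloor\quad(j\le J),\qquad M_j=\lfloor\delta-2D_j\rfloor\quad(J<j\le T).$$
At the start of round $j$ we will have found $M_j$ edge-disjoint perfect matchings. An edge of $H$ is \emph{unused} if it lies in none of them.

For $j\le J$ these matchings lie in $H_j$, and $L_j$ denotes the set of unused edges of $H_j$. At the start of round $J$ we will define a set $B$ of vertices, and during that round we will set aside a $k$-graph $F\subseteq H_{J+1}-B$. For $j>J$, every used edge lies in $H_j$ or meets $B$, and $L_j$ denotes the set of unused edges of $H_j-B$ which are not in $F$. We will maintain
\begin{equation}\label{codeg}
\Delta_2(L_j)=O(c_j),
\end{equation}
with an implicit constant independent of $j$. As $M_0=0$, all of this holds for $j=0$.

At the start of round $j$ we have revealed $H_j$ and, if $j\ge J$, the labels of all $k$-sets meeting $B$. The labels of the other members of $A_j$ are then independent and uniform in $(p_j,1]$. All our choices depend only on revealed information, and we abandon the construction if a claimed estimate on revealed quantities fails. Given the past, the random choices in any one round will fail with probability $O(1/n)$. So it suffices to check that the construction can be carried out when Lemma~\ref{degrees} and (H1)--(H4) hold and none of these choices fails.

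\subsection*{The vertices of low degree}
Suppose that we have reached round $J$. Let $\widehat d(v)=d_{H_J}(v)+(p-p_J)N$. By (H1),
\begin{equation}\label{predict}
d_H(v)=\widehat d(v)\pm\eta D_T/100.
\end{equation}
Let $B$ be the set of vertices with $\widehat d(v)\le d-(\sqrt2-5\eps)\tau$, and reveal the labels of all $k$-sets meeting $B$. The error in~\eqref{predict} is less than $\eps\tau$. So $B\subseteq B^*$, and by Lemma~\ref{degrees}(i) the minimum degree is attained in $B$. Thus $\delta$ can now be read off from the revealed information. We still need $t=\delta-M_J$ perfect matchings, and $D_J\le t\le3D_J$ by~\eqref{sizes}.

Let $G_B$ consist of the unused edges of $H$ which meet $B$. By~\eqref{codeg} and (H2), $\Delta_2(G_B)=O(c_J)$. Each $b\in B$ has degree $t+(d_H(b)-\delta)$ in $G_B$. By~\eqref{few} and~\eqref{cj}, at least $t/2$ of these edges meet $B$ only in $b$. Choose $d_H(b)-\delta\le4\tau$ of the latter uniformly at random, independently for each $b$. Let $W$ be the set of chosen edges. Each edge is chosen with probability at most $8\tau/t$, so by Lemma~\ref{chernoff}(i) we may assume that
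\begin{equation}\label{W}
\Delta_2(W)=O(c_T).
\end{equation}

In $G_B\setminus W$ every vertex of $B$ has degree exactly $t$, and every other vertex has smaller degree. Lemma~\ref{stars} applies, with (a) if $\kappa=1$ and with (b) otherwise. So $G_B\setminus W$ splits into $t$ matchings, each of which covers $B$ and has at most $|B|$ edges. List them in a random order as $Q_i$, for $M_J<i\le\delta$. Our $i$th perfect matching will contain $Q_i$, and its other edges will avoid $B$.

For $J\le j\le T$ we have $\delta-M_j\le3D_j$. So Lemma~\ref{chernoff}(i) allows us to assume that
\begin{equation}\label{Q}
\Delta_2\Big(\bigcup_{i>M_j}Q_i\Big)=O(c_j)\qquad(J\le j\le T).
\end{equation}
By~\eqref{few} and~\eqref{cj}, each vertex outside $B$ is covered by $O(\xi D_j)$ of the $Q_i$ with $i>M_j$.

\subsection*{Setting aside the excess degrees}
Put $z_v=\widehat d(v)-\delta-r$ for $v\notin B$, and $z_v=0$ for $v\in B$. By Lemma~\ref{degrees}(i) and the definition of $B$, we have $\eps\tau\le z_v\le4\tau$ for all $v\notin B$. Let $y=\sum_Sz_S$, where the sum is over all $(k-1)$-sets $S$. For $x\in A_J$, let
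$$\pi(x)=\frac{\prod_{v\in x}z_v}{\alpha_Jy}=O\Big(\frac{\tau}{\alpha_JN}\Big).$$
A member $x$ of $A_J-B$ has its label in the upper half of $(p_J,p_{J+1}]$ with conditional probability at least $D_J/(4\alpha_JN)$. By~\eqref{sizes}, this exceeds $\pi(x)$. So among the edges with such labels we can choose a random $k$-graph $F$ which contains each $x\in A_J$ independently with probability $\pi(x)$.

Apply (H4) to the vector $z/(4\tau)$. It shows that the expected degree of $v$ in $F$ is $(1+o(1))z_v$. The expected number of edges of $F$ at a given pair of vertices is $O(\tau/(\alpha_Jn))=O(\tau n^{-2/3})$. By Lemma~\ref{chernoff}(i) and~\eqref{predict}, we may assume that
\begin{equation}\label{F}
d_F(v)=d_H(v)-\delta-r\pm\eta D_T/50\quad(v\notin B),\qquad\Delta_2(F)=O(c_T).
\end{equation}

\subsection*{Round $j$, for $j<T$}
If $j<J$, then in this subsection we interpret $B$ and the $Q_i$ as empty. Let $G=L_j-B$. We first check that
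\begin{equation}\label{regular}
d_G(v)=(1-2\eta\pm\eta/5)D_j\qquad\text{for all }v\notin B.
\end{equation}
If $j\le J$, then $d_{L_j}(v)=d_H(v)-d_{H\setminus H_j}(v)-M_j$. Here $d_H(v)=d\pm2\xi D_j$, and deleting $B$ reduces the degree by $O(\xi D_j)$. So \eqref{regular} follows from (H1).

Suppose that $j>J$. The unused edges meeting $B$ lie in $W$ or in some $Q_i$ with $i>M_j$. By \eqref{few}, \eqref{cj}, \eqref{W} and~\eqref{Q}, only $O(\xi D_j)$ of them contain $v$. Similarly, by (H2), only $O(\xi D_j)$ edges of $H\setminus H_j$ contain $v$ and meet $B$. Hence
$$d_H(v)=M_j+d_G(v)+d_F(v)+d_{H\setminus H_j}(v)\pm O(\xi D_j).$$
When we substitute~\eqref{F} and (H1), the terms $d_H(v)$, $\delta$ and $r$ cancel. This gives~\eqref{regular}.

In this round we construct the perfect matchings with indices $M_j<i\le M_{j+1}$. We regard these indices as colours. There are $(1\pm\eta/10)D_j$ of them; for $j=J$ this uses $d-\delta\le2\xi D_J$. Give each edge $e\in G$ the list of those colours $i$ for which $Q_i$ covers no vertex of $e$. Each list has size at least $(1-\eta/5)D_j$. By \eqref{cj}, \eqref{codeg} and \eqref{regular}, Theorem~\ref{kahn} gives a proper colouring of $G$ from these lists. Each vertex outside $B$ misses at most $3\eta D_j$ colours.

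Now uncolour each edge of $G$ independently with probability $\gamma$. Let $Q_i'$ be the union of $Q_i$ and the edges which still have colour $i$. This is a matching. Let $U_i$ be the set of vertices it does not cover. Then $U_i\cap B=\emptyset$, and $k$ divides $|U_i|$. Since $Q_i$ covers $o(n)$ vertices, Lemma~\ref{chernoff}(i) allows us to assume that $|U_i|\ge\gamma n/2$ for all $i$.

Consider a $k$-set $x$ disjoint from $B$. At most $3k\eta D_j$ colours were missing at some vertex of $x$. Also, $O(c_j)$ colours appeared on an edge containing two vertices of $x$. For every other colour $i$, we have $x\subseteq U_i$ with probability $\gamma^k$, and these events are independent. So we may assume that the $U_i$ form a $(\gamma/2,3\gamma^kD_j)$-system.

The $k$-sets avoiding $B$ whose labels lie in the lower half of $(p_j,p_{j+1}]$ form a $(\rho/\alpha_j)$-thinning of $A_j-B$, where
$$\rho=\frac{p_{j+1}-p_j}2\ge\frac{D_j}{4n^{k-1}}\ge\frac{C_0\cdot3\gamma^kD_j}{(\gamma n/2)^{k-1}}.$$
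By (H3), with probability at least $1-1/n$ they contain edge-disjoint perfect matchings on the sets $U_i$. None of these edges lies in $F$. Adding these matchings to the $Q_i'$ gives the required perfect matchings of $H$.

Finally, each edge of $L_{j+1}$ either was uncoloured in this round or lies in $H_{j+1}\setminus H_j$. By Lemma~\ref{chernoff}(i) and (H2), we may assume that
$$\Delta_2(L_{j+1})\le\Delta_2(L_j)/4+O(c_j).$$
Since $c_j\le2c_{j+1}$, this preserves~\eqref{codeg} if the constant there is large enough.

\subsection*{Round $T$}
It remains to find $\delta-M_T\le3\gamma r$ perfect matchings. For $M_T<i\le\delta$, let $U_i$ be the set of vertices not covered by $Q_i$. These sets avoid $B$ and form a $(1/2,3\gamma r)$-system. The $k$-graph $(H\setminus H_T)-B$ is a $(\rho/\alpha_T)$-thinning of $A_T-B$, where
$$\rho=p-p_T\ge\frac r{n^{k-1}}\ge\frac{C_0\cdot3\gamma r}{(n/2)^{k-1}}.$$
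By (H3), it completes the system with probability at least $1-1/n$. We have now found $\delta$ edge-disjoint perfect matchings in $H$.

\subsection*{The remaining edges}
Let $H'$ consist of the edges which are still unused. Then
$$H'\subseteq L_T\cup F\cup W\cup(H\setminus H_T),$$
so $\Delta_2(H')=O(c_T)$. The maximum degree of $H'$ is $t'=\Delta-\delta$, and $2\tau\le t'\le4\tau$ by Lemma~\ref{degrees}(i).

Let $B^+$ be the set of vertices of $B^*$ whose degree in $H$ exceeds $d$. By Lemma~\ref{stars}, the edges of $H'$ which meet $B^+$ have a proper colouring with $t'$ colours. As before, we use (a) if $\kappa=1$ and (b) otherwise. By~\eqref{few} and~\eqref{cj}, only $O(\xi\tau)$ colours now appear at any vertex outside $B^+$. So each edge of $H'-B^+$ has at least $(1-\eps/2)t'$ colours which appear at none of its vertices. On the other hand, Lemma~\ref{degrees}(i) and the definition of $B^*$ give
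$$\Delta(H'-B^+)\le t'-5\eps\tau\le(1-\eps)t'.$$
Theorem~\ref{kahn} therefore extends the colouring to all of $H'$. Its $\Delta-\delta$ colour classes, together with the $\delta$ perfect matchings, partition the edges of $H$. This proves Theorem~\ref{main}.\qed

\begin{thebibliography}{99}

\bibitem{Bar} Zs.~Baranyai, On the factorization of the complete uniform hypergraph, in \emph{Infinite and Finite Sets}, North-Holland, 1975, 91--108.

\bibitem{Bell} T.~Bell, The Park--Pham theorem with optimal convergence rate, \emph{Electron. J. Combin.} 30 (2023); arXiv:2210.03691.

\bibitem{CFSS} A.~Chaterjee, A.~Ferber, M.~Sales and M.~Shurman, Almost all 3-uniform hypergraphs are Class 1, arXiv:2611.05622.

\bibitem{EW} P.~Erd\H{o}s and R.~J.~Wilson, On the chromatic index of almost all graphs, \emph{J. Combin. Theory B} 23 (1977), 255--257.

\bibitem{Feller} W.~Feller, Generalization of a probability limit theorem of Cram\'er, \emph{Trans. Amer. Math. Soc.} 54 (1943), 361--372.

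\bibitem{FLMN} A.~Ferber, K.~Luh, D.~Montealegre and O.~Nguyen, Packing loose Hamilton cycles, \emph{Combin. Probab. Comput.} 26 (2017); arXiv:1608.01278.

\bibitem{FV} A.~Ferber and V.~Vu, Packing perfect matchings in random hypergraphs, \emph{Random Structures Algorithms} 52 (2018); arXiv:1606.09492.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{FK05} A.~Frieze and M.~Krivelevich, On packing Hamilton cycles in $\eps$-regular graphs, \emph{J. Combin. Theory B} 94 (2005), 159--172.

\bibitem{FK12} A.~Frieze and M.~Krivelevich, Packing Hamilton cycles in random and pseudo-random hypergraphs, \emph{Random Structures Algorithms} 41 (2012), 1--22.

\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008), 1--28.

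\bibitem{KahnList} J.~Kahn, Asymptotically good list-colorings, \emph{J. Combin. Theory A} 73 (1996), 1--59.

\bibitem{KahnHit} J.~Kahn, Hitting times for Shamir's problem, \emph{Trans. Amer. Math. Soc.} 375 (2022), 627--668.

\bibitem{KKO1} F.~Knox, D.~K\"uhn and D.~Osthus, Approximate Hamilton decompositions of random graphs, \emph{Random Structures Algorithms} 40 (2012), 133--149.

\bibitem{KKO2} F.~Knox, D.~K\"uhn and D.~Osthus, Edge-disjoint Hamilton cycles in random graphs, \emph{Random Structures Algorithms} 46 (2015), 397--445.

\bibitem{KS} M.~Krivelevich and W.~Samotij, Optimal packings of Hamilton cycles in sparse random graphs, \emph{SIAM J. Discrete Math.} 26 (2012), 964--982.

\bibitem{KO} D.~K\"uhn and D.~Osthus, Hamilton decompositions of regular expanders: applications, \emph{J. Combin. Theory B} 104 (2014), 1--27.

\bibitem{MNSZ} E.~Mossel, J.~Niles-Weed, N.~Sun and I.~Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.

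\bibitem{Riordan} O.~Riordan, Random cliques in random graphs and sharp thresholds for $F$-factors, \emph{Random Structures Algorithms} 61 (2022), 619--637.

\end{thebibliography}
\end{document}
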